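\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}

\title[Scattering rigidity by continuation of isometries]{Scattering rigidity for analytic metrics by continuation of isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short and elementary proof of the theorem of Guedes Bonthonneau, Guillarmou and J\'ez\'equel that an analytic manifold of Anosov type is determined by its scattering map. The proof needs no assumption on the trapped set or on conjugate points: two compact connected analytic Riemannian manifolds with strictly convex boundary and the same scattering map are isometric.
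\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq 2$ whose boundary is non-empty and strictly convex, that is, has positive definite second fundamental form. We call \emph{chord} a unit speed geodesic $\gamma:[0,\ell]\to M$, $\ell>0$, with both ends on $\pl M$. The \emph{scattering data}
\[
{\rm Sc}(M,g):=\big\{(\dot\gamma(0),\dot\gamma(\ell))\in (T_{\pl M}M)^2 \,\big|\, \gamma:[0,\ell]\to M \textrm{ is a chord}\big\}
\]
record where and in which direction each chord enters and leaves $M$. They do not record its length. If $\nu$ is the inward unit normal, then $T_{\pl M}M=T\pl M\oplus\R\nu$, so the data of two manifolds can be compared once their boundaries are identified by an isometry. The \emph{scattering rigidity} problem asks whether these data determine $(M,g)$.

For smooth metrics the answer is known in few situations, such as simple surfaces \cite{Wen}. For analytic metrics, the results closest to ours are the following.
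\begin{itemize}
\item Vargo \cite{Vargo} showed that the scattering data and the lengths together determine a non-trapping analytic manifold, under a mild condition on conjugate points and without convexity.
\item Herreros--Vargo \cite{HV} removed the need for the lengths, still for non-trapping manifolds, under a further condition on conjugate points.
\item Yi--Zhang \cite{YZ} proved Lorentzian analogues when no null geodesic is trapped.
\item Guedes Bonthonneau--Guillarmou--J\'ez\'equel \cite{GGJ} allowed trapped geodesics, in the setting that we now recall.
\end{itemize}

A manifold $(M,g)$ as above is of \emph{Anosov type} if it has no conjugate points and if the unit vectors whose geodesics never reach $\pl M$, in either time direction, form a hyperbolic set for the geodesic flow. Negative curvature implies both properties. The main theorem of \cite{GGJ} is:

\begin{theorem}[{\cite[Theorem 2]{GGJ}}]\label{Th1}
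Two analytic manifolds of Anosov type with analytic boundary that have the same boundary metric and the same scattering data are isometric, by an analytic diffeomorphism equal to the identity on the boundary.
\end{theorem}

The proof in \cite{GGJ}, the only one we know of, goes through the resolvent of the geodesic flow and radial estimates for the analytic wave front set. They show that the normal operator of the X-ray transform has an analytic kernel off the diagonal, and this kernel is then used to embed both manifolds in a Hilbert space. Here we give a proof that uses only textbook Riemannian geometry and the identity theorem for analytic functions. Neither dynamical assumption enters, so we obtain a statement that contains Theorem \ref{Th1}:

\begin{theorem}\label{Th2}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be compact connected analytic Riemannian manifolds of dimension $n\geq 2$, with non-empty analytic strictly convex boundary. Suppose that $(\pl M_1,g_1|_{T\pl M_1})=(\pl M_2,g_2|_{T\pl M_2})$ and ${\rm Sc}(M_1,g_1)={\rm Sc}(M_2,g_2)$. Then there is an analytic diffeomorphism $\psi:M_1\to M_2$ with $\psi^*g_2=g_1$ and $\psi|_{\pl M_1}=\Id$.
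\end{theorem}

The condition $n\geq 2$ is implicit in \cite{GGJ}, since all intervals have the same scattering data. Convexity cannot simply be dropped: the complements of a small ball in the round $\mathbb{S}^n$ and in the round $\R\mathbb{P}^n$ have the same scattering data (see \cite{CW} for related examples). We do not recover the microlocal results of \cite{GGJ}, which are of independent interest.

\medskip
\textbf{Method of proof}: The data first give an isometry between collars of the boundaries (Lemma \ref{collar}). We continue it analytically along all paths, for as long as we remain in both manifolds. Two things could go wrong: the continuation could reach the boundary of one manifold before that of the other, or it could return to the boundary as a different isometry. We exclude both at once by considering a \emph{shortest} path along which one of them happens. Such a path is a geodesic running to the boundary, so the scattering data apply to it and to its neighbours, and they give a contradiction (Proposition \ref{key}). Trapped geodesics never come up.

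Several ingredients are classical. The continuation of analytic isometries goes back to Myers \cite{Myers}. In the Calder\'on problem it was used by Lee--Uhlmann \cite{LeeU} under topological assumptions, and Lassas--Uhlmann \cite{LassasU} worked with a space of germs. The proof of Lemma \ref{collar} combines Michel's use of the first variation formula \cite{Michel} with the length comparison of Lassas--Sharafutdinov--Uhlmann \cite[Theorem 2.1]{LSU}; the statement also appears in \cite{GGJ}. Minimizing length between two parts of the boundary of a covering is a familiar device in comparison geometry, see for instance \cite{Lawson}.

The closest argument is that of Vargo \cite{Vargo}. He continues the collar isometry to a point $x$ along the geodesic that arrives with direction $v$, shows that the image of $x$ is locally constant in $v$, and concludes because the unit sphere is connected. With trapping, the directions that come from the boundary may form a disconnected set, and this step fails. The shortest path argument replaces it, while Lemma \ref{focus} replaces the condition on conjugate points by which lengths are recovered in \cite{HV}.

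\medskip
\textbf{Notations}: Analytic means real analytic, up to the boundary. We write $\mathring M$ for the interior of $M$, $SM$ for its unit tangent bundle, $\pl_-SM$ for the unit vectors at $\pl M$ that point strictly inwards, and $\gamma_v$ for the geodesic with initial velocity $v$. A \emph{path} is a Lipschitz curve defined on a compact interval. The common boundary of $M_1$ and $M_2$ is denoted by $N$. Its two analytic structures agree, because an isometry is linear in normal coordinates.

\section{Scattering map and the space of germs}

\subsection{Geometric preliminaries}

Let $(M,g)$ be one of the manifolds of Theorem \ref{Th2}. The analytic map $(r,y)\mapsto\exp_y(r\nu)$ identifies a neighbourhood of $\pl M$ with $[0,\eps)\times\pl M$, on which
\[
g=\dd r^2+h(r)
\]
for an analytic family $h(r)$ of metrics on $\pl M$. If $\eps$ is small, this family extends analytically to $|r|<\eps$. Attaching $(-\eps,\eps)\times \pl M$ to $M$, we obtain an analytic Riemannian manifold $M_e\supset M$ without boundary.

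Strict convexity means that $\ddot r<0$ wherever a geodesic of $M_e$ is tangent to $\pl M$. Such a geodesic is outside $M$ just before and just after the tangency. Therefore:
\begin{equation}\label{transverse}
\textit{a geodesic segment in $M$ meets $\pl M$ only at its ends, and only transversally.}
\end{equation}

For $v\in S\mathring M\cup\pl_-SM$, let $\tau(v)\in(0,\infty]$ be the first positive time at which $\gamma_v$ meets $\pl M$. When it is finite, we define the exit point and the exit vector by
\[
E(v):=\gamma_v(\tau(v)),\qquad S(v):=\dot\gamma_v(\tau(v)).
\]
By \eqref{transverse} and the implicit function theorem, the condition $\tau<\infty$ is open, and $\tau$, $E$, $S$ are analytic where it holds. If $v_s$ is a smooth curve of such vectors with a fixed base point, the first variation formula reads
\begin{equation}\label{variation}
\pl_s\tau(v_s)=g\big(S(v_s),\pl_sE(v_s)\big).
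\end{equation}
The \emph{scattering map} is the restriction of $S$ to $\pl_-SM$, and ${\rm Sc}(M,g)$ is its graph. With an index $i$ referring to $M_i$, the hypothesis of Theorem \ref{Th2} says that $S_1$ and $S_2$ have the same domain and the same values on inward vectors at $N$.

\begin{lemma}\label{focus}
Let $q\in\mathring M$. There is no non-empty open subset of $S_qM$ on which $E$ is defined and constant.
\end{lemma}

If $M$ has no conjugate points, as in Theorem \ref{Th1}, this is immediate, since $\exp_q$ is then locally injective.

\begin{proof}
Suppose that $E=y$ on such a set, and let $V$ be a connected component of $\{v\in S_qM\,|\,\tau(v)<\infty\}$ that meets it. By analyticity $E=y$ on $V$, so by \eqref{variation} $\tau$ is a constant $c$ on $V$. A limit of geodesics that reach $y$ at time $c$ also does, so $V$ is closed as well as open. As $n\geq 2$, we get $V=S_qM$.

Some geodesic from $q$ is a shortest path to $\pl M$, hence $c=d(q,\pl M)$. But then every geodesic from $q$ is a shortest path to $\pl M$, and so arrives at $y$ with velocity $-\nu$. These geodesics must all coincide, which is absurd.
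\end{proof}

\subsection{The metric near the boundary}

From now on, the hypotheses of Theorem \ref{Th2} are in force. We choose the same $\eps$ for the two extensions $M_e^1$ and $M_e^2$, and write $g_i=\dd r^2+h_i(r)$ on $U:=(-\eps,\eps)\times N$.

\begin{lemma}\label{collar}
We have $g_1=g_2$ on $U$.
\end{lemma}

\begin{proof}
If not, analyticity gives $h_1(r)-h_2(r)=r^ka(r)$, where $k\geq 1$ and $a(r)$ is an analytic family of symmetric tensors with $a(0)\not\equiv0$. Exchanging the indices if necessary, we find a unit vector $\xi\in TN$ with $a(0)(\xi,\xi)>0$.

Put $v_s=\xi\cos s+\nu\sin s$ for small $s>0$. For either metric, $r<0$ along $\gamma_\xi$ at all small positive times, so $\tau_i(v_s)\to0$ as $s\to0$. The right-hand side of \eqref{variation} is the same for both metrics, and therefore
\[
\tau_1(v_s)=\tau_2(v_s).
\]
Let $\gamma(t)=(r(t),y(t))$ be the $g_1$-chord with initial velocity $v_s$. For small $s$ it lies in $U$ and its velocity is uniformly close to $\xi$. Except at its ends, we thus have
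\[
|\dot\gamma|_{g_1}^2-|\dot\gamma|_{g_2}^2=r^ka(r)(\dot y,\dot y)>0 .
\]
So the $g_2$-length of $\gamma$ is less than $\tau_1(v_s)=\tau_2(v_s)$, which is the length of a $g_2$-chord with the same ends. This is impossible for small $s$, because short geodesics are minimizing.
\end{proof}

We may now regard $U$ as a common open subset of $M_e^1$ and $M_e^2$.

\subsection{The space of germs}

Let $\mc G$ be the set of germs of analytic isometries from open subsets of $M_e^1$ to open subsets of $M_e^2$. A germ $f$ has a source $\pi_1(f)\in M_e^1$, a target $\pi_2(f)\in M_e^2$, and a differential $\dd f$ at its source. The germs of one isometry at all points of its domain form a \emph{sheet}, and we give $\mc G$ the usual topology, with the sheets as a basis. It is Hausdorff by the identity theorem, and $\pi_1,\pi_2$ are local homeomorphisms. In particular, a path in $M_e^i$ has at most one lift to $\mc G$ with a given initial point. The metric $\pi_1^*g_1=\pi_2^*g_2$ makes each component of $\mc G$ a Riemannian manifold, and both projections local isometries. We consider the closed sets
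\[
\mc X:=\pi_1^{-1}(M_1)\cap\pi_2^{-1}(M_2),\qquad
\pl\mc X:=\{f\in\mc X\,|\,\pi_1(f)\in N\textrm{ or }\pi_2(f)\in N\}.
\]
Notice that $\mc X\setminus\pl\mc X$ is open in $\mc G$.

By Lemma \ref{collar}, the identity of $U$ defines a sheet $\mc U\simeq U$, on which $\pi_1=\pi_2$ and $\mc X$ is given by $r\geq0$. The set
\[
\mc B:=\mc U\cap\pl\mc X=\{\Id_y\,|\,y\in N\}
\]
of germs of the identity at boundary points is compact, and $\pl\mc X\setminus\mc B=\pl\mc X\setminus\mc U$ is closed.

\begin{lemma}\label{compact}
For every $L>0$, the paths in $\mc X$ of length at most $L$ that start in a given compact set all lie in one compact subset of $\mc X$.
\end{lemma}

\begin{proof}
Take $\rho>0$ smaller than the injectivity radius of $M_e^i$ at every point of $M_i$, for $i=1,2$. Let $f\in\mc X$ and $x_i=\pi_i(f)$. The map $\exp_{x_2}\circ\,\dd f\circ\exp_{x_1}^{-1}$ is an analytic diffeomorphism between the balls of radius $\rho$ about $x_1$ and $x_2$. Its germ at $x_1$ is $f$, so it is an isometry by the identity theorem. By uniqueness of lifts, its sheet contains every path of length less than $\rho$ that starts at $f$. Hence the closed ball of radius $2\rho/3$ about $f$ in $\mc G$ is compact.

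A compact set $K\subset\mc X$ is covered by finitely many balls of radius $\rho/3$ centred in $K$. So the points of $\mc X$ at distance at most $\rho/3$ from $K$ again form a compact set. It remains to repeat this step $\lceil 3L/\rho\rceil$ times.
\end{proof}

The heart of the argument is the next statement, which we prove in Section \ref{sec:key}.

\begin{proposition}\label{key}
No path in $\mc X$ joins $\mc B$ to $\pl\mc X\setminus\mc B$.
\end{proposition}

\section{Proof of Theorem \ref{Th2}}

Let $\mc C$ be the set of germs that can be joined to $\mc B$ by a path in $\mc X$. Proposition \ref{key} says that $\mc C\cap\pl\mc X=\mc B$. A point of $\mc C$ therefore lies either in the open set $\mc X\setminus\pl\mc X$ or in the sheet $\mc U$. In both cases,
\begin{equation}\label{local}
\mc C=\pi_1^{-1}(M_1)=\pi_2^{-1}(M_2)\quad\textrm{in a neighbourhood of this point.}
\end{equation}

It follows that every path in $M_1$ lifts to $\mc C$, starting from any germ of $\mc C$ above its initial point. Indeed, a lift defined on $[0,t]$ extends a little further by \eqref{local}. A lift defined on $[0,t)$ has finite length and stays in a compact subset of $\mc X$ by Lemma \ref{compact}, so it extends to $[0,t]$, with values in $\mc C$.

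Given $x\in M_1$, choose a path from $x$ to a point $y\in N$. Lifting this path and its reverse gives mutually inverse maps between the fibres of $\pi_1|_{\mc C}$ above $x$ and above $y$. The latter fibre is the single germ $\Id_y$. Hence $\pi_1:\mc C\to M_1$ is bijective, and by symmetry so is $\pi_2:\mc C\to M_2$. By \eqref{local}, the bijection
\[
\psi:=\pi_2\circ(\pi_1|_{\mc C})^{-1}:M_1\to M_2
\]
agrees near each point $x$ with the germ of $\mc C$ above $x$. It is thus an analytic diffeomorphism with $\psi^*g_2=g_1$, and it is the identity near $N$. \qed

\section{Continuation from the boundary to the boundary}\label{sec:key}

We now prove Proposition \ref{key}. The first step replaces an arbitrary path by an open family of geodesics.

\begin{lemma}\label{shortest}
Suppose that some path in $\mc X$ joins $\mc B$ to $\pl\mc X\setminus\mc B$. Then there are a germ $f\in\pl\mc X\setminus\mc B$ and a non-empty open set $W$ of unit vectors at $\pi_1(f)$ such that
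\begin{equation}\label{sameexit}
S_1(w)=S_2(\dd f\,w)\quad\textrm{for all } w\in W,
\end{equation}
both sides being defined.
\end{lemma}

\begin{proof}
The set $\mc B$ is compact, and $\pl\mc X\setminus\mc B$ is closed and disjoint from it. By Lemma \ref{compact} and the Arzel\`a--Ascoli theorem, there is a shortest path between them in $\mc X$. We parametrize it by arc length as $\sigma:[0,\ell]\to\mc X$, with
\[
f:=\sigma(0)\in\pl\mc X\setminus\mc B,\qquad \sigma(\ell)\in\mc B .
\]
If $\sigma$ met $\pl\mc X$ at an intermediate time, one of its two pieces would be a shorter such path. So $\sigma((0,\ell))$ lies in the open set $\mc X\setminus\pl\mc X$, where it is locally minimizing. Hence $\sigma$ is a geodesic of $\mc G$. Its projections are geodesic segments in $M_1$ and $M_2$, and by \eqref{transverse} they are transverse to $N$ whenever they meet it.

For a unit vector $w$ at $\pi_1(f)$, let $\sigma_w$ be the geodesic of $\mc G$ issued from $f$ whose projections have initial velocities $w$ and $\dd f\,w$. Take $w$ close to the initial velocity of $\pi_1\circ\sigma$. By transversality at time $0$, the geodesic $\sigma_w$ immediately enters $\mc X\setminus\pl\mc X$. By continuity, and transversality at time $\ell$, it stays there until it crosses $\mc B$, at a time close to $\ell$. At that moment both projections reach $N$, and they have the same velocity because $\pi_1=\pi_2$ on $\mc U$. This is \eqref{sameexit}.
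\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that such a path exists, and take $f$ and $W$ from Lemma \ref{shortest}. At least one of the points $y:=\pi_1(f)$ and $q:=\pi_2(f)$ lies in $N$. Exchanging $M_1$ with $M_2$, and $f$ with $f^{-1}$, we may assume that $y\in N$. The scattering maps agree, so \eqref{sameexit} becomes a statement about $M_2$ alone:
\[
S_2(w)=S_2(\dd f\,w)\quad\textrm{for all } w\in W.
\]
Following the two geodesics backwards from their common exit vector, we see that the $g_2$-geodesic from $q$ with velocity $\dd f\,w$ is a final segment of the $g_2$-chord from $y$ with velocity $w$.

If $q\in N$, this segment is the whole chord by \eqref{transverse}. Then $q=y$ and $\dd f\,w=w$ for all $w\in W$, so $\dd f=\Id$. A germ of isometry is determined by its value and its differential, hence $f=\Id_y\in\mc B$. This is a contradiction.

If $q\notin N$, then for every $w\in W$ the $g_2$-geodesic from $q$ with velocity $-\dd f\,w$ leaves $M_2$ at $y$. So $E_2$ is constant on the non-empty open set $-\dd f(W)\subset S_qM_2$, which contradicts Lemma \ref{focus}.
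\end{proof}

\end{document}
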